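\documentclass[aps,pre,onecolumn,notitlepage]{revtex4-2}
\usepackage{amsmath,amssymb}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Eq}[1]{Eq.~(\ref{#1})}
\newcommand{\sect}[1]{\medskip\noindent{\bf #1.--}}

\begin{document}

\title{Chaos and thermalization without ergodicity:\\ a proof for subsystems with a product coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two chaotic subsystems of dimension $d$ that exchange particles through a few hopping terms of strength $\lambda$. Each term is a product of two subsystem operators, modeled by Gaussian matrices, so the number of random parameters is only of the order of the number of levels. We prove that the onset of chaos and the onset of ergodicity are separated, as Vardi and Cohen found numerically. For $\lambda\le d^{-1-\epsilon}$ the local spectrum is unperturbed. In the whole range $d^{-1+\epsilon}\le\lambda\le d^{-\epsilon}$ the level statistics is that of the Gaussian orthogonal ensemble, and eigenstate thermalization holds in mean square for every fixed observable. Yet an eigenstate occupies at most a fraction $\lambda^2d^{o(1)}$ of the energy shell. The entanglement saturates at a third border, $\lambda\sim d^{-1/2}$. The proof rests on a bound for the partial traces of the resolvent that holds down to the many-body level spacing.
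\end{abstract}

\maketitle

\section{Introduction}

When two chaotic systems are brought into weak contact, random matrix theory suggests that their states mix over a Lorentzian of golden-rule width \cite{Wigner}. The eigenstate thermalization hypothesis (ETH) \cite{Deutsch,Srednicki} suggests that the resulting eigenstates look thermal. Vardi and Cohen \cite{VC} tested this picture on two Bose-Hubbard subsystems that exchange particles. From numerics and scaling estimates they inferred two borders. At $\lambda_{\rm mix}$ the level statistics becomes that of the Gaussian orthogonal ensemble (GOE). Only at a much larger coupling $\lambda_{\rm erg}$ do the eigenstates fill the energy shell.

The first border has also been described by perturbation theory \cite{Srivastava,Lakshminarayan} and by field theory \cite{Altland}. Particle-number conservation was recently included, with independent Gaussian blocks as the coupling \cite{HKB}. Proofs are available for the Rosenzweig-Porter model \cite{LSY,SW,Benigni,CEH} and for a direct sum of coupled Wigner blocks \cite{SYY}. In these rigorous results a Hamiltonian of dimension $D$ has of order $D^2$ independent entries.

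A physical contact is different. It is a sum of a few \emph{products}, such as $\hat a^\dagger\hat b$. Even if both factors are random matrices, there are only of order $D$ random parameters, and the entries of the coupling are strongly dependent. For tensor products with two large factors, the rigorous results known to us concern the global spectrum \cite{FanMa,CollinsYuan}. They do not resolve individual levels.

Here we keep the product structure and the particle-number selection rule. We prove GOE statistics, ETH, and the absence of ergodicity for all couplings between the two borders, up to arbitrarily small powers of the dimension. We also determine the entanglement of the eigenstates to leading order.

The new step is an estimate of the effect of the product structure. It is controlled by the entanglement of the eigenstates, which can in turn be controlled by induction on the energy scale. The other tools are borrowed: recursive moment bounds \cite{HKR,LS}, descent through the scales \cite{KY}, and the deduction of ETH from two resolvents \cite{CES}. The GOE statistics is identified by the loop-equation criterion of Bourgade and Huang \cite{BH}. Guionnet, Huang and Wang \cite{GHW} used the same passage from weak ETH to that criterion for polynomials of Wigner matrices.

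\sect{Outline} Sections~II and~III define the model and the measures, and Section~IV states the results. Section~V bounds the width of the eigenstates. Section~VI contains the main estimate. ETH and the level statistics are derived from it in Sections~VII and~VIII. The borders are discussed in Section~IX, and Section~X is a summary. The Appendix checks the assumptions on the uncoupled spectra.

\section{The model}

Subsystems $A$ and $B$ have eigenstates $a$ and $b$, of order $d$ in number, with energies $\epsilon_a$ and $\epsilon_b$ in a fixed interval. The eigenstates are grouped into a fixed number of cells. All states of a cell have the same particle number, and one particle number may be split into several energy ranges.

The Hilbert space $\mathcal H$ is spanned by the product states $i=(a,b)$ with a given total particle number. It splits into sectors $x$, each a product of two cells, with projectors $P_x$. With one cell per particle number, $x$ is the occupation difference of \cite{VC}. The Hamiltonian is
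\begin{equation}
H_A+H_B+\lambda\sum_{\kappa=1}^K\big(\hat a_\kappa^\dagger\hat b_\kappa+\text{H.c.}\big),
\end{equation}
where the number $K\ge1$ of contact bonds is fixed.

Chaos within the subsystems enters through the Gaussian form of the ETH ansatz. We take $X^\kappa=\sqrt d\,(\hat a_\kappa+\hat a_\kappa^\dagger)$ and $Y^\kappa=\sqrt d\,(\hat b_\kappa+\hat b_\kappa^\dagger)$ to be independent real symmetric matrices with independent centered Gaussian entries. The variances $s^\kappa_{aa'}$ and $s^\kappa_{bb'}$ are constants that depend only on the two cells involved, which allows a band profile. They vanish unless the particle numbers differ by one.

Subtract a reference energy $E_0$ and multiply by $d^2$. The Hamiltonian becomes $H=H_0+V$, where $H_0$ has the levels $\varepsilon_{ab}=d^2(\epsilon_a+\epsilon_b-E_0)$ and
\begin{equation}
V=\sqrt W\sum_\kappa X^\kappa\otimes Y^\kappa\quad\text{restricted to }\mathcal H,\qquad W=(\lambda d)^2 .
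\end{equation}
In these units the many-body level spacing is of order $1$, the subsystem level spacing is of order $d$, and the golden-rule width is of order $W$. An element of $V$ between sectors $x$ and $y$ has variance $W\sigma_{xy}$, with $\sigma_{xy}=\sum_\kappa s^\kappa_{aa'}s^\kappa_{bb'}$.

We write $A\prec A'$ if, for all $\delta,n>0$ and large $d$, the inequality $|A|\le d^{\delta}A'$ holds with probability at least $1-d^{-n}$. All quantities below have moments bounded by powers of $d$, so such bounds survive averaging. They also hold simultaneously in the spectral parameters, by a union bound on a fine grid. The letter $C$ denotes constants.

The uncoupled spectra are given, and are subject to the following conditions.
\begin{itemize}
\item[(A1)] An interval of length $1/d$ contains $\prec1$ of the energies $\epsilon_a$, and $\prec1$ of the energies $\epsilon_b$.
\item[(A2)] For $R\ge1$, the number of levels with $|\varepsilon_i|\le R$ is $\prec R$.
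\item[(A3)] The density of states is smooth on the scale $W$. Namely, there are constants $c_0>0$ and $g_x=\Lambda_x+ip_x$ such that
\[
F_x(\zeta)\equiv\sum_{i\in x}\frac1{\varepsilon_i-\zeta}=g_x+O(d^{-c_0})\qquad\text{for }\ |\zeta|\le Wd^{c_0},\ \ \im\zeta\ge Wd^{-c_0}.
\]
\item[(A4)] $(\sigma p)_x>0$ for every $x$, and the sectors with $p_x>0$ are connected by the nonzero $\sigma_{xy}$.
\end{itemize}
A constant change of the energy unit makes $\sum_xp_x=1$. Then $p_x$ is the microcanonical probability of sector $x$, and the mean level spacing is $\pi$.

\section{The eigenstates and their measures}

Let $\psi_\nu$ be real eigenstates of $H$, with energies $E_\nu$. The occupations of the unperturbed basis and the participation number are
\begin{equation}
p_i^{(\nu)}=\psi_\nu(i)^2,\qquad \mathcal M_\nu=\Big[\sum_i\big(p_i^{(\nu)}\big)^2\Big]^{-1}.
\end{equation}
The entanglement entropy between $A$ and $B$ is denoted by $S_\nu$.

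The participation number $\mathcal M_{\rm shl}$ of the energy shell is computed from the average of $p_i^{(\nu)}$ over the levels in a window \cite{VC}. For a window of $n$ levels this average is at most $1/n$, so $\mathcal M_{\rm shl}\ge n$. A window of fixed width in the original units has $n$ of order $d^2$. Ergodicity means that $\mathcal M_\nu/\mathcal M_{\rm shl}$ is of order unity.

Given one complex number $\zeta_x$ per sector, put $\zeta=\sum_x\zeta_xP_x$ and $m(\zeta)=(H_0-\zeta)^{-1}$. The thermal value of an observable $f$ is
\begin{equation}\label{thermal}
\av f=\frac{\Tr[f\im m(\zeta^0)]}{\Tr[\im m(\zeta^0)]},\qquad \zeta^0_x=W\sum_y\sigma_{xy}g_y .
\end{equation}
The weight in sector $x$ is a Wigner Lorentzian, with shift $\re\zeta_x^0$ and half-width $W(\sigma p)_x$. By (A3), $\av{P_x}=p_x+O(d^{-c_0})$.

\section{The route to ergodicity}

Fix any small $\epsilon>0$ and let $d\to\infty$. Write $G(z)=(H-z)^{-1}$, and $G_0(z)$ for the resolvent of $H_0$.

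\sect{The perturbative regime} Let $\lambda\le d^{-1-\epsilon}$, assume (A1) and (A2), and put $\varrho=d^{-\epsilon/8}$. If $|z|\le1/\varrho$ and $z$ is at distance at least $\varrho$ from the unperturbed levels, then in trace norm
\begin{equation}\label{pert}
\|G(z)-G_0(z)\|_1\prec d^{-\epsilon/2}.
\end{equation}
Thus the local spectrum is that of the uncoupled system. A level with $|\varepsilon_i|\le1/(2\varrho)$, at distance at least $2\varrho$ from the others, gives rise to an eigenstate with $p_i^{(\nu)}\to1$.

\sect{The Wigner regime} Let $d^{-1+\epsilon}\le\lambda\le d^{-\epsilon}$ and assume (A1)--(A4). Put $\ell=d^{c_1}$, for any fixed $0<c_1\le\min(\epsilon,c_0)/3$. Our main result consists of the following four statements.

\smallskip\noindent
(a) \emph{Chaos.} Let $E$ be uniform in $[-\ell,\ell]$ and independent of $H$. The point process $\{E_\nu-E\}$ converges in distribution to the bulk process of the GOE, that is, to ${\rm Sine}_1$ with density $1/\pi$.

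\smallskip\noindent
(b) \emph{Thermalization.} For every deterministic operator $f$ on $\mathcal H$ with $\|f\|\le1$, the matrix elements between the eigenstates satisfy
\begin{equation}\label{eth}
\frac1\ell\;\E\sum_{|E_\nu|,|E_{\nu'}|\le2\ell}\big|f_{\nu\nu'}-\av f\,\delta_{\nu\nu'}\big|^2\prec\ell^{-1/3}.
\end{equation}
The window contains of order $\ell$ levels.

\smallskip\noindent
(c) \emph{No ergodicity.} All eigenstates with $|E_\nu|\le W$ obey
\begin{equation}\label{part}
\sum_i|\varepsilon_i|\,p_i^{(\nu)}\prec W,\qquad \min(W,d)\prec\mathcal M_\nu\prec W .
\end{equation}
Hence $\mathcal M_\nu/\mathcal M_{\rm shl}\prec\lambda^2$ for a shell of order $d^2$ levels. If also $\lambda\le d^{-1/4-\epsilon}$, then $\mathcal M_\nu=Wd^{o(1)}$.

\smallskip\noindent
(d) \emph{Entanglement.} With probability tending to one, all these eigenstates have
\begin{equation}\label{ent}
S_\nu=\ln\min(W,d)+o(\ln d).
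\end{equation}

\smallskip
The proof has two small parameters:
\begin{equation}
\mu=\frac1W+\frac1d,\qquad \xi=\sqrt W\mu=\frac1{\lambda d}+\lambda\le2d^{-\epsilon}.
\end{equation}

\section{The width of the eigenstates}

\subsection{A weighted norm of the coupling}

For $1\le\theta\le d^2$ define the weights
\begin{equation}
t_{ab}=\frac1{|\varepsilon_{ab}|+\theta},\qquad r_a=\frac1d+\sum_bt_{ab},\qquad c_b=\frac1d+\sum_at_{ab},
\end{equation}
with $t_{ab}=0$ outside $\mathcal H$. The same letters denote the corresponding diagonal matrices. Dyadic summation of (A1) and (A2) gives
\begin{equation}\label{weights}
\Tr t,\ \Tr r,\ \Tr c\prec1,\qquad \|r\|,\ \|c\|\prec\frac1\theta+\frac1d .
\end{equation}
We use the matrix Khintchine inequality \cite{Tropp}. For fixed matrices $M_k$ of size polynomial in $d$, and independent standard Gaussians $\omega_k$, it states that
\begin{equation}\label{nck}
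\Big\|\sum_k\omega_kM_k\Big\|^2\prec\Big\|\sum_kM_kM_k^\dagger\Big\|+\Big\|\sum_kM_k^\dagger M_k\Big\| .
\end{equation}
In particular, for nonnegative diagonal matrices $u$ and $v$,
\begin{equation}\label{Ybound}
\|u^{1/2}Yv^{1/2}\|^2\prec\|u\|\Tr v+\|v\|\Tr u,
\end{equation}
and likewise for $X$. We omit the index $\kappa$ when treating a single term.

Apply \Eq{nck} to $t^{1/2}(X\otimes Y)t^{1/2}$ at fixed $Y$. The $X$-average of its square is at most $Ct^{1/2}(1\otimes YcY)t^{1/2}$. This operator is block diagonal in $a$. By Eqs.~(\ref{weights}) and (\ref{Ybound}), each block has norm $\prec1/\theta+(1/\theta+1/d)^2\le C/\theta$. Therefore
\begin{equation}\label{TVT}
\|t^{1/2}Vt^{1/2}\|\prec\sqrt{W/\theta}.
\end{equation}
We combine this with the identity $t^{-1/2}Gt^{-1/2}=[t(H_0-z)+t^{1/2}Vt^{1/2}]^{-1}$.

For the perturbative regime take $\theta=1$. The entries of $t(H_0-z)$ have modulus at least $\varrho^2/3$, and the perturbation is $\prec d^{-\epsilon}$. So $\|t^{-1/2}(G-G_0)t^{-1/2}\|\prec\varrho^{-4}d^{-\epsilon}$. Since $\Tr t\prec1$, this proves \Eq{pert}. Integration over a circle of radius $\varrho$ gives the statement about an isolated level.

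\subsection{Confinement in energy}

From now on we are in the Wigner regime. Fix a small $\delta>0$, and put $B=d^\delta$ and $\eta_0=BW$. Let $|E|\le W$ and $\eta_0\le y\le d^2$. Taking $\theta=y$ gives $\|t^{-1/2}G(E+iy)t^{-1/2}\|\le4$ with high probability, and hence $\im G\le4t$. For $y>d^2$ we have $\im G\le1/y$.

The spectral theorem gives the operator inequality
\begin{equation}\label{absG}
|G(E+i\eta)|\le5\int_\eta^\infty\im G(E+iy)\,\frac{dy}y .
\end{equation}
The weights increase as $\theta$ decreases, and \emph{we now set $\theta=W$ for the rest of the paper}. We obtain the operator bound
\begin{equation}\label{start}
|G(E+i\eta)|\prec t\qquad\text{for }|E|\le W,\ \eta\ge\eta_0 .
\end{equation}

If $|E_\nu|\le W$, the projector on $\psi_\nu$ is at most $2\eta_0|G(i\eta_0)|$. Hence $\sum_ip_i^{(\nu)}/t_i\prec\eta_0$. Since $\delta$ is arbitrary, this is the first bound in \Eq{part}.

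By Markov's inequality and (A2), all but a fraction $\prec1/B$ of the weight lies on $\prec BW$ basis states. It follows that $\mathcal M_\nu\prec W$, and that the Shannon entropy of $p_i^{(\nu)}$ is at most $\ln W+o(\ln d)$. The entanglement entropy exceeds neither this entropy nor $\ln(Cd)$. This proves the upper bounds in (c) and (d).

\section{The resolvent on the scale of the level spacing}

\subsection{States as matrices}

Regard a vector $u\in\mathcal H$ as the matrix $(u_{ab})$. Its operator norm $\|u\|$ is its largest Schmidt coefficient, and $\|u\|_2$ is its length. Define
\begin{equation}
\tn u=\|r^{-1/2}u\|+\|uc^{-1/2}\| .
\end{equation}
By \Eq{weights},
\begin{equation}\label{norms}
\|u\|\prec\mu^{1/2}\tn u,\qquad \|u\|_2\prec\tn u,\qquad \tn{P_xu}\le\tn u .
\end{equation}
We write $|u)(v|$ and $(u|J|v)$ for dyads and matrix elements \emph{without} complex conjugation.

Let $\hat u$ stand for either $r^{-1/2}u$ or $uc^{-1/2}$. Define four linear maps $\mathcal T$ on operators by sending $|u)(v|$ to $\hat u\hat v^T$ or to $\hat u^T\hat v$. They are weighted partial traces, so they preserve positivity. Let $\mathcal N(O)$ be the largest of the four norms $\|\mathcal T(O)\|$. We need three facts.

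First, if $u=\sum_k\omega_ku_k$ is a Gaussian vector with covariance $O=\sum_k|u_k)(\bar u_k|$, then \Eq{nck} says that
\begin{equation}\label{gauss}
\tn u^2\prec\mathcal N(O).
\end{equation}

Second, $\mathcal N(t)\prec1$. Indeed $\sum_bt_{ab}/r_a\le1$. In $\sum_at_{ab}/r_a$, the terms with $|\varepsilon_{ab}|\le d$ are $\prec1$ in number, and each is at most $1$. The other terms are at most $d/|\varepsilon_{ab}|$, and their sum is $\prec1$ by (A1). The sums with $c_b$ are treated in the same way.

Third, let $\mathcal D$ be the set of $\zeta$ with
\[
\im\zeta_x\ge c_2W,\qquad |\re\zeta_x|\le C_2\im\zeta_x,\qquad |\zeta_x|\le3\eta_0 .
\]
By (A4) we can choose $c_2>0$ and $C_2\ge2$ so that $z+\zeta^0+o(W)$ is in the interior of $\mathcal D$ whenever $|\re z|\le W$ and $0\le\im z\le\eta_0$. For $\zeta\in\mathcal D$, the diagonal operator $m=m(\zeta)$ has $|m_i|\le Ct_i$, and
\begin{equation}\label{mult}
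\tn{mu}\le CW^{-1}\mu^{-1/2}\|u\|,\qquad\text{hence}\qquad \tn{Wmu}\prec\tn u .
\end{equation}

To prove \Eq{mult} it suffices to treat one sector. For $W\ge d$, write $m=i\int_0^\infty e^{-i\tau(H_0-\zeta)}d\tau$. The operator $e^{-i\tau H_0}$ multiplies $u$ by unitaries on the left and on the right. So $\|mu\|\le C\|u\|/W$, while $r^{-1}$ and $c^{-1}$ are at most $d\le2/\mu$.

For $W<d$ we use a standard bound \cite{HJ}. Entrywise multiplication by a matrix $(k_{ab})$ increases the operator norm at most by the largest length of a row of $k$, and the same holds for columns. For $k_{ab}=r_a^{-1/2}m_{ab}$, the squared length of a row is at most $C\sum_bt_{ab}^2/r_a\le C/W$. This is the required bound, because $\mu\le2/W$. The weight $c$ is handled by columns.

\subsection{Integration by parts}

Let $\tilde X,\tilde Y$ be independent copies of the Gaussian matrices, and let $\tilde\E$ be the average over them. For each $\kappa$ define, restricted to $\mathcal H$,
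\[
\tilde V_\kappa=\sqrt W\,\tilde X^\kappa\otimes\tilde Y^\kappa,\qquad V'_\kappa=\sqrt W\,\tilde X^\kappa\otimes Y^\kappa,\qquad V''_\kappa=\sqrt W\,X^\kappa\otimes\tilde Y^\kappa,
\]
and put $\tilde V=\sum_\kappa\tilde V_\kappa$. Gaussian integration by parts, once in $X$ and once in $Y$, gives the exact identity
\begin{equation}\label{ibp}
\E[V\Phi]=\E\big[\tilde V\,D\Phi(\tilde V)\big]+\sum_\kappa\E\big[\tilde V_\kappa\,D^2\Phi(V'_\kappa,V''_\kappa)\big].
\end{equation}
Here $\Phi$ is a smooth function of $H$ with bounded derivatives, and $D$ is the directional derivative.

The first term involves only the covariance of $V$. This is the covariance of a matrix with independent entries. The only other pairing would involve the pair $(a,b')$ made from two coupled states $(a,b)$ and $(a',b')$, and it has the wrong particle number. Thus
\begin{align}
\tilde\E\big[\tilde V\,(u|\tilde V|v)\big]&=W\sum_{xy}\sigma_{xy}P_x\big[\,|u)(v|+|v)(u|\,\big]P_y,\label{c1}\\
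\tilde\E\big[\tilde VO\tilde V\big]&=\Sigma[O]+W\sum_{xy}\sigma_{xy}P_xO^TP_y,\qquad \Sigma[O]\equiv W\sum_{xy}\sigma_{xy}P_x\Tr(P_yO).\label{c2}
\end{align}

The product structure enters only through the last term of \Eq{ibp}. The relevant average is itself a product operator, restricted to $\mathcal H$:
\begin{equation}
U\equiv\tilde\E\big[\tilde V_\kappa\,(u_1|V'_\kappa|u_2)\,(u_3|V''_\kappa|u_4)\big]=W^{3/2}\,\mathsf A\otimes\mathsf B,
\end{equation}
where
\[
\mathsf A_{aa'}=s_{aa'}\,(u_1Yu_2^T+u_2Yu_1^T)_{aa'},\qquad \mathsf B_{bb'}=s_{bb'}\,(u_3^TXu_4+u_4^TXu_3)_{bb'} .
\]
By \Eq{Ybound}, $\|c^{1/2}Yc^{1/2}\|\prec\mu^{1/2}$. The variances are constant on finitely many blocks, so $\|\mathsf A\|\prec\mu^{1/2}\tn{u_1}\,\tn{u_2}$, and similarly for $\mathsf B$. The vector $Uv$ consists of blocks of the matrix $W^{3/2}\mathsf Av\mathsf B$. Equations (\ref{norms}) and (\ref{mult}) now give the key estimate
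\begin{equation}\label{key}
\tn{mUv}\prec\xi\,\tn v\prod_{k=1}^4\tn{u_k}.
\end{equation}
It holds for all vectors at once, so they may depend on $X$ and $Y$.

To apply it, represent the resolvent by an auxiliary Gaussian vector:
\begin{equation}\label{dyad}
G(z)=\E_\phi\,|\phi)(\phi|,\qquad \phi=\sum_\nu\omega_\nu(E_\nu-z)^{-1/2}\psi_\nu .
\end{equation}
The covariance of $\phi$ is $|G|$. Suppose that
\begin{equation}\label{hyp}
\mathcal N(|G(z)|)\prec B .
\end{equation}
Then $\tn\phi^2\prec B$ by \Eq{gauss}, and $\Tr|G|=\E_\phi\|\phi\|_2^2\prec B$.

We use an independent copy of $\phi$ for each resolvent in an expression. Since $DG(J)=-GJG$, a direction of differentiation $J$ appears only through a number $(\phi|J|\phi')$. Now let the explicit $V$ occur in the combination $mVG$. In the last term of \Eq{ibp}, the average $\tilde\E$ then produces a vector $mU\phi$. By \Eq{key}, \emph{that term carries a factor $\xi$}. Its other factors are dyads and scalar products of vectors, which are bounded by \Eq{norms}.

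\subsection{The self-consistent equation}

Put $\Sigma=\Sigma[G]$ and $\underline{VG}=VG+\Sigma G$. The definition of $G$ gives, for every $\zeta$,
\begin{equation}\label{dyson}
m\,\underline{VG}=m-G+m(z+\Sigma-\zeta)G .
\end{equation}
Let $\mathcal T$ be one of the four partial traces, or the map $O\mapsto\Tr(fO)$ for a deterministic $f$ of bounded norm. In each case $\mathcal T$ sends $|u)(v|$ to a matrix of norm $\prec\tn u\,\tn v$.

Let $z=E+i\eta$ with $|E|\le W$ and $1\le\eta\le\eta_0$, and let $\zeta\in\mathcal D$. We claim that \Eq{hyp} implies
\begin{equation}\label{Z}
\|Z\|\prec B^C\Psi,\qquad Z\equiv\mathcal T(m\,\underline{VG}),\qquad \Psi\equiv(\eta^{-1}+\xi)^{1/3},
\end{equation}
with an absolute constant $C$.

We first describe the derivatives of $Z$, using the right side of \Eq{dyson}. Note that $\|z+\Sigma-\zeta\|\prec BW$, and that $\Sigma[\,|u)(v|\,]$ has norm at most $CW\|u\|_2\|v\|_2$. By Eqs.~(\ref{mult}) and (\ref{dyad}), each first or second derivative of $Z$ is an average of finitely many terms of the following form. There is one number $(\phi|J|\phi')$ for each direction $J$, multiplied by a matrix of norm $\prec B^C$ that does not depend on the directions. The same holds for $Z^\dagger$, with conjugated vectors.

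Consider $\mathcal E=\E\tr(ZZ^\dagger)^p$, where $\tr$ is the normalized trace and $p\ge2$. Write the first factor as $\mathcal T(mVG)+\mathcal T(m\Sigma G)$, and apply \Eq{ibp} to the explicit $V$. Three kinds of terms arise.
\begin{itemize}
\item[(i)] The first derivative acts on the adjacent $G$. By \Eq{c2} it cancels $\mathcal T(m\Sigma G)$. What remains is a sum of terms $\mathcal T(WmP_xGP_yG)$, which are averages of $\mathcal T[\,|WmP_x\phi)(GP_y\phi|\,]$.
\item[(ii)] The first derivative acts on one of the other $2p-1$ factors. By \Eq{c1}, the first factor becomes a sum of terms $\mathcal T[\,|WmP_x\phi)(GP_y\phi'|\,]$.
\item[(iii)] The second derivative acts. By \Eq{key}, the first factor becomes a matrix of norm $\prec B^C\xi$. At most two of the other factors are differentiated.
\end{itemize}
In (i) and (ii), the vector $GP_y\phi'$ is Gaussian with covariance $GP_y|G|P_yG^\dagger\le\eta^{-2}|G|$. By \Eq{gauss}, the first factor therefore has norm $\prec B/\eta$.

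H\"older's inequality, for the trace and for the expectation, now gives
\[
\mathcal E\prec B^C(\eta^{-1}+\xi)\sum_{k=1}^3\mathcal E^{1-k/2p}.
\]
The exponent $C$ does not depend on $p$, because at most three factors have been replaced. Hence $\mathcal E^{1/2p}\prec B^C\Psi$. The size of $Z$ is $O(d)$ and $p$ is arbitrary, so \Eq{Z} follows from Markov's inequality.

\subsection{Descent to the level spacing}

Let $\mathcal P(\eta)$ be the statement that $\mathcal N(|G(E+iy)|)\prec1$ for all $|E|\le W$ and $y\ge\eta$. It holds for $\eta=\eta_0$ by \Eq{start}. Fix $\epsilon'>0$. Take $\delta<\min(\epsilon,c_0)$ so small that $B^C\Psi$ is below a negative power of $d$ whenever $\eta\ge d^{\epsilon'}$.

Assume $\mathcal P(B\eta)$, where $d^{\epsilon'}\le\eta\le\eta_0$. Since $|G(E+iy)|\le B|G(E+iBy)|$, \Eq{hyp} holds for $\eta\le y\le\eta_0$. So \Eq{Z} holds simultaneously for these $z=E+iy$ and for all $\zeta\in\mathcal D$.

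We may therefore insert the random value $\hat\zeta=z+\Sigma$, provided it belongs to $\mathcal D$. This removes the last term of \Eq{dyson}, and leaves
\begin{equation}\label{sc}
\|\mathcal T[G-m(\hat\zeta)]\|\prec B^C\Psi .
\end{equation}
With $f=P_x$ and (A3), we obtain $\Tr(P_xG)=g_x+o(1)$. Hence $\hat\zeta=z+\zeta^0+o(W)$ lies in the interior of $\mathcal D$. At $y=\eta_0$ we do have $\hat\zeta\in\mathcal D$, because $\im\Sigma\ge0$ and $\|\Sigma\|\prec W$. By continuity in $y$, it stays in $\mathcal D$ down to $y=\eta$.

Equation (\ref{sc}) and $\mathcal N(t)\prec1$ now give $\mathcal N(\im G)\prec1$ on this range. By \Eq{absG}, $\mathcal P(\eta)$ follows.

Finitely many steps bring $\eta$ below $d^{\epsilon'+\delta}$. Going further down to $\eta=1$ costs at most this factor, and $\epsilon'$ and $\delta$ are arbitrary. We conclude that
\begin{equation}\label{main}
\mathcal N(|G(E+i\eta)|)\prec1,\qquad \Tr|G(E+i\eta)|\prec1\qquad\text{for }|E|\le W,\ \eta\ge1 .
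\end{equation}
The same bounds hold for $\eta$ above any fixed positive constant.

\sect{The local law} From here on $\zeta=\zeta^0$ and $m=m(\zeta^0)$. In trace norm, $\|m(\hat\zeta)-m\|_1\prec\|\hat\zeta-\zeta^0\|/W$. Our choice of $\ell$ makes $\xi$, $d^{-c_0}$, $\ell/W$ and $W^{-1/2}$ all $O(\ell^{-3})$. Thus, for bounded deterministic $f$, $|z|\le4\ell$ and $\eta\ge1$,
\begin{equation}\label{ll}
\Tr f(G-m)\prec\eta^{-1/3},\qquad \|z+\Sigma-\zeta\|\prec W\eta^{-1/3}.
\end{equation}
For $\eta\ge d^{\epsilon'}$ this follows from \Eq{sc} as $\delta\to0$. For smaller $\eta$ it follows from \Eq{main}, since $\epsilon'$ is arbitrary. The case $f=1$ shows that $[-2\ell,2\ell]$ contains of order $\ell$ levels.

We also record a consequence of (A3) and of Cauchy's estimate for $F_x'$. Up to errors $O(d^{-c_0})$,
\begin{equation}\label{msums}
\Tr(P_xm)=g_x,\qquad W\Tr(P_xm^2)=0,\qquad W\Tr(P_x|m|^2)=\frac{p_x}{(\sigma p)_x}.
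\end{equation}

\sect{Entanglement and participation} The projector on $\psi_\nu$ is at most $|G(E_\nu+i)|$. So \Eq{main} gives $\|\psi_\nu\|^2\prec\mu$. This is the largest Schmidt weight, and it bounds every $p_i^{(\nu)}$. The lower bounds in Eqs.~(\ref{part}) and (\ref{ent}) follow.

For $\lambda\le d^{-1/4-\epsilon}$, add $\max_i|u_i|/t_i^{1/2}$ to the norm $\tn u$, and include the maps $O\mapsto O_{ii}/t_i$ in $\mathcal N$. Equations (\ref{norms}) and (\ref{gauss}), the bound $\mathcal N(t)\prec1$, and the second part of \Eq{mult} remain valid. Since $|m_iu_i|/t_i^{1/2}\le CW^{-1/2}\|u\|$, \Eq{key} holds with $\xi+W\mu^{3/2}$ in place of $\xi$. This is still below a negative power of $d$, so the same descent gives $|G|_{ii}\prec t_i$. Hence $p_i^{(\nu)}\prec1/W$, which completes the proof of (c) and (d).

\section{The ETH measure}

To prove (b), take $z=i\eta$ with $\eta=2\ell$. By \Eq{main}, $\Tr|G|^2\prec1/\eta$. Let $(G',m')$ be either $(G,m)$ or $(G^\dagger,m^\dagger)$, and for bounded deterministic operators define
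\[
L(f_1,f_2)=\E\Tr(f_1Gf_2G').
\]
Substitute for the first $G$ from \Eq{dyson}. The term with $m$ alone is $\prec(W\eta)^{-1/2}$, by the Cauchy-Schwarz inequality. The term with $z+\Sigma-\zeta$ is $\prec\eta^{-4/3}$, by \Eq{ll}.

In the remaining term apply \Eq{ibp}. Its second-derivative part is $\prec\xi$. The transposed terms of \Eq{c2} are single traces of three resolvents, and are $\prec\eta^{-2}$. Apart from these, the derivative of $G$ cancels $\Sigma G$, and the derivative of $G'$ gives
\[
\sum_{xy}\sigma_{xy}\,\E\big[\Tr(f_1WmP_xG')\,\Tr(P_yGf_2G')\big].
\]
The second trace is $\prec1/\eta$. In the first trace we replace $G'$ by $m'$, using \Eq{ll}. Up to an error $\prec\eta^{-4/3}$,
\begin{equation}\label{ladder}
L(f_1,f_2)=\sum_{xy}W\Tr(f_1P_xmm')\,\sigma_{xy}\,h_y,\qquad h_y\equiv L(P_y,f_2).
\end{equation}
The coefficients are bounded, by \Eq{msums}. We now take $f_1=P_x$ to find $h$.

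If $G'=G$, \Eq{msums} gives $h_x\prec\eta^{-4/3}$ at once.

If $G'=G^\dagger$, it gives the stationary golden-rule equation
\begin{equation}
(\sigma p)_x\,h_x-p_x(\sigma h)_x\prec\eta^{-4/3}.
\end{equation}
Consider the homogeneous version of this fixed linear system. It forces $h_x=0$ where $p_x=0$. Elsewhere it reads $\sum_y\sigma_{xy}p_y(h_x/p_x-h_y/p_y)=0$, so $h_x/p_x$ is constant by (A4). Hence $h_x-p_x\sum_yh_y\prec\eta^{-4/3}$. Moreover $\sum_yh_y=\eta^{-1}\E\Tr(f_2\im G)$, which is $\prec\eta^{-4/3}$ by \Eq{ll} if $\av{f_2}=0$.

Let $f$ be Hermitian and put $\mathring f=f-\av f$. In both cases \Eq{ladder} now gives $L(\mathring f,\mathring f)\prec\eta^{-4/3}$. Therefore
\[
\frac1{4\eta^2}\,\E\sum_{|E_\nu|,|E_{\nu'}|\le\eta}|\mathring f_{\nu\nu'}|^2\le\E\Tr(\mathring f\,\im G\,\mathring f\,\im G)\prec\eta^{-4/3}.
\]
This is \Eq{eth}. A general $f$ is a combination of two Hermitian operators.

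\section{The spectral statistics}

We use Theorem~1.9 of \cite{BH} with $\beta=1$, in the following form. Let $s(w)$ be the Stieltjes transform of a random finite point configuration plus a real constant, with all moments finite. For $w_1,\dots,w_n\notin\mathbb R$ put $s_j=s(w_j)$ and $\Phi=\prod_{j\ge2}s_j$. Let $\Phi_j$ be this product with $s_j$ omitted. Suppose that, along a sequence of such configurations, for every $n$ and uniformly on compact subsets of $\mathbb C\setminus\mathbb R$,
\begin{equation}\label{loop}
\E\Big[\big(s'(w_1)+s_1^2+1\big)\Phi+2\sum_{j\ge2}\Phi_j\,\partial_{w_j}\frac{s_1-s_j}{w_1-w_j}\Big]\to0 .
\end{equation}
Then the configurations converge in distribution, in the vague topology, to ${\rm Sine}_1$ with density $1/\pi$.

We verify \Eq{loop} for $s(w)=\Tr G(E+w)-\sum_x\Lambda_x$. The expectation now includes the energy $E$. Write $G_j=G(E+w_j)$. By complex conjugation we may assume $\im w_1>0$.

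\subsection{Replacing observables by thermal values}

Put $k_\nu=1/(1+|E_\nu-E|)$, so that $\sum_\nu k_\nu\prec1$ by \Eq{main}. For a bounded deterministic $f$ consider
\[
Q=\sum_{\nu\nu'}|\mathring f_{\nu\nu'}|^2k_\nu k_{\nu'} .
\]
The average of $k_\nu k_{\nu'}$ over $E$ is at most $C/\ell$. By \Eq{eth}, the pairs inside $[-2\ell,2\ell]$ contribute $\prec\ell^{-1/3}$ to $\E Q$.

In every other pair one level is at distance more than $\ell$ from $E$. The sum of $k_\nu^2$ over such levels is $\prec1/\ell$. The matrix $|\mathring f_{\nu\nu'}|^2$ has bounded row and column sums, and hence bounded norm. So these pairs contribute $\prec\ell^{-1/2}$, and $\E Q\prec\ell^{-1/3}$.

Let $R_1$ and $R_2$ be functions of $H$ whose eigenvalues are $O(k_\nu)$, and let $f'$ be bounded. The Cauchy-Schwarz inequality gives $\Tr(\mathring fR_1f'R_2)\prec Q^{1/2}$. This applies to $G_j$, to $G_j^2$, and to $G(z')$ with $z'=E+i\ell^{1/8}$.

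In particular, the resolvent identity gives $\Tr\mathring f[G_1-G(z')]\prec\ell^{1/8}Q^{1/2}$, while \Eq{ll} gives $\Tr\mathring f[G(z')-m]\prec\ell^{-1/24}$. Also $\Tr(G_1-m)=s_1-i+O(d^{-c_0})$. Thus, for bounded deterministic $f$ and $f'$, and up to errors whose root mean square is $\prec\ell^{-1/24}$,
\begin{equation}\label{replace}
\Tr f(G_1-m)=\av f\,(s_1-i),\qquad \Tr(fG_j^qf'G_1)=\av f\av{f'}\Tr(G_j^qG_1)\quad(q=1,2).
\end{equation}
All these traces are $\prec1$. So the replacements can also be made inside the expectation of a product.

\subsection{The loop equations}

Take the trace of \Eq{dyson} at $z=E+w_1$, multiply by $\Phi$, and apply \Eq{ibp}. The second-derivative term is $\prec\xi$, and $z\Tr(mG_1)\prec\ell/W$. We have $Ds_j(J)=-\Tr(G_j^2J)$. With $f_x=WmP_x$, Eqs.~(\ref{c1}) and (\ref{c2}) give
\begin{align}
\E[(s_1-i)\Phi]=\sum_{xy}\sigma_{xy}\,\E\Big[&\Tr(f_xG_1)\,\Tr\big(P_y(G_1-m)\big)\,\Phi+\Tr(f_xG_1P_yG_1)\,\Phi\nonumber\\
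&+2\sum_{j\ge2}\Tr(f_xG_j^2P_yG_1)\,\Phi_j\Big]+o(1).
\end{align}
By \Eq{msums}, up to $O(d^{-c_0})$,
\[
\Tr(f_xm)=0,\qquad \av{P_y}=p_y,\qquad \av{f_x}=\frac i2\,\frac{p_x}{(\sigma p)_x}.
\]
Hence $\sum_{xy}\sigma_{xy}\av{f_x}\av{P_y}=i/2$ to the same accuracy, and the details of the model drop out. Equation (\ref{replace}) leaves
\begin{equation}
\E[(s_1-i)\Phi]=\frac i2\,\E\Big[\big((s_1-i)^2+\Tr G_1^2\big)\Phi+2\sum_{j\ge2}\Tr(G_j^2G_1)\,\Phi_j\Big]+o(1).
\end{equation}
Now $(s_1-i)^2+2i(s_1-i)=s_1^2+1$ and $\Tr G_1^2=s'(w_1)$. The trace $\Tr(G_j^2G_1)$ is the differentiated difference quotient in \Eq{loop}. So the last equation is \Eq{loop}, and (a) is proved.

\section{The regime borders}

Up to factors $d^{o(1)}$, the onset of chaos and of thermalization is at $\lambda_{\rm mix}=1/d$. There the golden-rule width equals the many-body level spacing. Ergodicity is excluded for $\lambda\le d^{-\epsilon}$.

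In the notation of \cite{VC}, the dimensionless coupling is $\tilde\lambda\sim\sqrt W$ and the dimensionless bandwidth is $b\sim d^2$. Their estimate $\tilde\lambda_{\rm erg}\sim\sqrt b$ corresponds to $\lambda_{\rm erg}\sim1$, and it is confirmed as a lower bound. The small parameter of the proof, $\xi=\lambda_{\rm mix}/\lambda+\lambda/\lambda_{\rm erg}$, contains exactly these two borders.

In \cite{VC} a small ratio $\mathcal M_\nu/\mathcal M_{\rm shl}$ is interpreted as a lack of ETH thermalization. In the present model thermalization is already achieved at the first border. Taking $f=P_x$ in \Eq{eth} shows that almost every eigenstate in the window has the microcanonical distribution over the sectors. Any other fixed observable takes the value (\ref{thermal}), which belongs to an ensemble of classically negligible width. A small participation ratio means only that this width is smaller than the shell.

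Equation (\ref{ent}) gives a third border, at $\lambda\sim d^{-1/2}$, where the golden-rule width equals the level spacing of a subsystem. Below it the entanglement entropy is $\ln\mathcal M_\nu$ to leading order. Above it the entropy has saturated at $\ln d$, although the eigenstates are far from ergodic. Such saturation was found for random sparse vectors in \cite{DK}. Here it is established for the eigenstates of a Hamiltonian.

\section{Summary}

For two chaotic subsystems with a product coupling, we have proved that GOE statistics and ETH hold throughout the range between the mixing border and the ergodic border, while the eigenstates occupy a vanishing fraction of the energy shell. A single contact bond suffices. The dependence among the entries of the coupling acts like an extra product operator, which is small compared with the golden-rule width because the eigenstates are entangled.

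The result has the following limits.
\begin{itemize}
\item The hopping operators are Gaussian models, so this is not a proof for the deterministic Bose-Hubbard Hamiltonian.
\item The number of sectors is fixed, and the borders are located up to $d^{o(1)}$. The dependence of $\lambda_{\rm mix}$ on the particle number, estimated in \cite{VC}, is not tested.
\item Statements (a) and (b) involve an average over a small energy window.
\item The two bounds on $\mathcal M_\nu$ are shown to match only for $\lambda\le d^{-1/4-\epsilon}$, and the ergodic regime itself is not treated.
\end{itemize}

\appendix
\section{The uncoupled spectra}

We check that the assumptions hold for typical spectra. Condition (A1) only excludes bunching of levels. It holds for rigid spectra, and for independent levels by the Chernoff bound.

Let the spectra of $A$ and $B$ be random and independent of each other. In each cell let the mean density be $d\rho(\epsilon)$, with a fixed $\rho$ of bounded variation, and suppose that
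\[
\operatorname{Var}\sum_ah(\epsilon_a)\le Cd\int|h|^2\qquad\text{for all }h,
\]
and likewise for $B$. This is true for independent levels. It is also true when the two-level cluster function is absolutely integrable, as for Wigner-Dyson sequences.

The mean number of levels with $|\varepsilon_i|\le R$ is at most $CR$. Markov's inequality for dyadic $R$ gives (A2) with probability tending to one.

For (A3), write $F_x(\zeta)=\sum_{ab}h(\epsilon_a+\epsilon_b)$ with $h(u)=[d^2(u-E_0)-\zeta]^{-1}$. Its mean is the Stieltjes transform of the Lipschitz function $\rho_A*\rho_B$ at the point $E_0+\zeta/d^2$. It therefore equals a constant $g_x$ up to $O(|\zeta|^{1/2}/d)$.

Split each counting measure into its mean and its fluctuation. The product of the two fluctuations contributes at most $Cd^2\int|h|^2\le C/\im\zeta$ to the variance of $F_x$. The Fourier transform of $h$ is $O(d^{-2})$, so each mixed term contributes at most $C/d$.

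Take $c_0=\epsilon/6$ and a grid of spacing $Wd^{-3c_0}$, which has $O(d^{8c_0})$ points. By Chebyshev's inequality, (A3) fails somewhere on the grid with probability $O(d^{11c_0-2\epsilon})\to0$. The bound $|F_x'|\le\im F_x/\im\zeta$ extends it between the grid points.

\begin{thebibliography}{99}
\bibitem{Wigner} E. P. Wigner, Ann. Math. {\bf 62}, 548 (1955).
\bibitem{Deutsch} J. M. Deutsch, Phys. Rev. A {\bf 43}, 2046 (1991).
\bibitem{Srednicki} M. Srednicki, Phys. Rev. E {\bf 50}, 888 (1994).
\bibitem{VC} A. Vardi and D. Cohen, \emph{Quantum thermalization and the route to ergodicity}, arXiv:2508.00949.
\bibitem{Srivastava} S. C. L. Srivastava, S. Tomsovic, A. Lakshminarayan, R. Ketzmerick, and A. B\"acker, Phys. Rev. Lett. {\bf 116}, 054101 (2016).
\bibitem{Lakshminarayan} A. Lakshminarayan, S. C. L. Srivastava, R. Ketzmerick, A. B\"acker, and S. Tomsovic, Phys. Rev. E {\bf 94}, 010205 (2016).
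\bibitem{Altland} A. Altland, J. Telles de Miranda, and T. Micklitz, \emph{Tensor product random matrix theory}, arXiv:2404.10919.
\bibitem{HKB} J. Himmelsbach, M. F. I. Kieler, and A. B\"acker, \emph{Entanglement in bipartite systems with symmetry: coupled chaotic kicked Bose-Hubbard systems}, arXiv:2607.29165.
\bibitem{LSY} B. Landon, P. Sosoe, and H.-T. Yau, Adv. Math. {\bf 346}, 1137 (2019).
\bibitem{SW} P. von Soosten and S. Warzel, Lett. Math. Phys. {\bf 109}, 905 (2019).
\bibitem{Benigni} L. Benigni, Ann. Inst. H. Poincar\'e Probab. Statist. {\bf 56}, 2822 (2020).
\bibitem{CEH} G. Cipolloni, L. Erd\H{o}s, and J. Henheik, \emph{On a Rosenzweig-Porter-type model}, arXiv:2607.02446.
\bibitem{SYY} B. Stone, F. Yang, and J. Yin, \emph{A random matrix model towards the quantum chaos transition conjecture}, arXiv:2312.07297.
\bibitem{FanMa} Z. Fan and R. Ma, \emph{Kronecker-product random matrices and a matrix least squares problem}, arXiv:2406.00961.
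\bibitem{CollinsYuan} B. Collins and W. Yuan, \emph{Strong convergence for tensor GUE random matrices}, arXiv:2407.09065.
\bibitem{HKR} Y. He, A. Knowles, and R. Rosenthal, Probab. Theory Relat. Fields {\bf 171}, 203 (2018).
\bibitem{LS} J. O. Lee and K. Schnelli, Probab. Theory Relat. Fields {\bf 171}, 543 (2018).
\bibitem{KY} A. Knowles and J. Yin, Probab. Theory Relat. Fields {\bf 169}, 257 (2017).
\bibitem{CES} G. Cipolloni, L. Erd\H{o}s, and D. Schr\"oder, Commun. Math. Phys. {\bf 388}, 1005 (2021).
\bibitem{BH} P. Bourgade and J. Huang, \emph{Loop equations characterize random matrix statistics}, arXiv:2607.07617.
\bibitem{GHW} A. Guionnet, J. Huang, and X. Wang, \emph{Bulk universality for polynomials of Wigner matrices}, arXiv:2612.10014.
\bibitem{Tropp} J. A. Tropp, Found. Comput. Math. {\bf 12}, 389 (2012), Theorem 1.5.
\bibitem{HJ} R. A. Horn and C. R. Johnson, \emph{Topics in Matrix Analysis} (Cambridge University Press, 1991), Sec.~5.5.
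\bibitem{DK} G. De Tomasi and I. M. Khaymovich, Phys. Rev. Lett. {\bf 124}, 200602 (2020).
\end{thebibliography}

\end{document}
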